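# Instance optimality of low-rank tensor truncation with dimension-independent constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic truncation method for tensor trains, Tucker tensors and all other tree formats whose error constant does not depend on the order of the tensor. At rank $R$, its squared error is at most $(R+1)/(R+1-r)$ times the best squared error at rank $r\le R$. Under the Unique Games Conjecture, no polynomial-time method beats $R/(R+1-r)$ in the Tucker format. Charging one price for all ranks turns the truncation into an instance optimal adaptive solver with dimension-independent constants.

## 1 Introduction

Low-rank methods for problems in $d$ variables rest on three truncation procedures: the higher-order SVD [DDV00], the TT-SVD [Ose11] and the hierarchical SVD [Gra10]. Best approximation in these formats is NP-hard [HL13]. The three procedures come within the factors $\sqrt d$, $\sqrt{d-1}$ and $\sqrt{2d-3}$ of the best error. These factors pass into the analysis of rank-adaptive algorithms of the form

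$$\boxed{\text{Iterate}}\longrightarrow\boxed{\text{Estimate}}\longrightarrow\boxed{\text{Truncate}}$$

See [Bac23] for a survey. The loss is real: the standard Tucker algorithms attain the factor $\sqrt d$ [FG25], and Section 4.1 gives a similar example for the TT-SVD. To our knowledge, it has been open whether any efficient truncation has a constant independent of $d$, even if the ranks may be multiplied by a fixed number.

We show that such a truncation exists. For a tensor $F$ in any tree format, it returns $w$ of rank at most $R$ with

$$\|F-w\|^2\le\frac{R+1}{R+1-r}\,\inf_{\operatorname{rank}v\le r}\|F-v\|^2\qquad(1\le r\le R).\tag{1.1}$$

The factor is $r+1$ at rank $r$, $2$ at rank $2r-1$, and $1+\varepsilon$ at rank $\lceil r/\varepsilon\rceil+r-1$. The work is of the same order as for classical truncation.

The approach comes from adaptive finite elements, where coarsening is a classical route to optimality [BDD04]. For the heat equation, Feischl, Gräßle and Niederkofler [FGN26] first reduce an estimator by a fixed factor. They then coarsen all time slabs at one common price $\beta=\tau^2/B$ and double the budget $B$ until the result passes a test. We adopt this scheme, with the matricizations of a tensor in the role of the slabs.

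One obstacle is new. Time slabs are disjoint, so their errors add up. Matricizations all contain the same entries, so one error component can be charged $d$ times. We therefore subtract the price from the squared singular values at every matricization, and an error component can then pay only until it is used up. This subtraction and its accounting are those of the Frequent Directions sketch [Lib13, GLPW16], which descends from [MG82] and is related to the local-ratio method [BE85]. We add two observations. The accounting survives the passage from one matricization to the next, and an adjoint sweep converts the subtracted energy into an error bound without raising any rank.

The closest earlier result we know is [MWZ24], which reaches the factor $1+\varepsilon$ with a rank bound that grows at least linearly in $d$. The solvers in [BD15, BS17] have quasi-optimal ranks with constants that grow with $d$. In [BD15], the truncation constant also forces about $\log d$ inner iterations per step, and the bound for the intermediate ranks is exponential in that number. Our proof covers hierarchically semiseparable (HSS) matrices of size $n$ as well, for which [ACK+25] obtains the factor $O(\log(n/r))$ in the squared error.

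The results are restricted to networks without loops, and the solver needs a well-conditioned operator. At $R=r$, the bound (1.1) improves the classical one only if $r+1$ is smaller than the classical squared constant. Some dependence on the rank is unavoidable there, as we prove.

Section 2 introduces the formats and the algorithm. Section 3 states and proves the optimality theorems. Section 4 contains the lower bounds.

## 2 Model problem and algorithm

### 2.1 Arrays and admissible formats

Let $\mathcal I$ be a countable set and $\mathcal H=\ell^2(\mathcal I)$, real or complex. Norms of arrays and of the matrices extracted from them are Frobenius norms.

A *cut* $t$ is a subset of $\mathcal I$ arranged as a product $\mathcal I_t\times\mathcal J_t$. It extracts a matrix $x^{[t]}$ from every $x\in\mathcal H$. For a bounded operator $S$ on $\ell^2(\mathcal I_t)$, let $S_{[t]}$ be the operator on $\mathcal H$ that replaces $x^{[t]}$ by $Sx^{[t]}$ and keeps all other entries. There are two kinds of cuts.

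- At a *rank cut*, $\operatorname{rk}_t(x)$ is the rank of $x^{[t]}$, and every $S$ is admissible.
- At an *index cut*, $\operatorname{rk}_t(x)$ is the number of nonzero rows of $x^{[t]}$, and the diagonal $S$ are admissible.

A *format* is a list of cuts $t=1,\dots,m$, with $m\ge1$, such that

$$\operatorname{rk}_t(S_{[t']}x)\le\operatorname{rk}_t(x)\qquad\text{for all }x,\text{ all }t'<t\text{ and all }S\text{ admissible at }t'.\tag{2.1}$$

**Tensor formats.** Let $\mathcal I$ be a product of $d$ index sets, called modes. Choose a family of nonempty proper subsets of $\{1,\dots,d\}$, any two of which are nested or disjoint. Each member $t$ defines a rank cut whose rows are indexed by the modes in $t$. List subsets before their supersets. The singletons give the Tucker format, the sets $\{1,\dots,k\}$ give tensor trains, and a binary dimension tree gives the hierarchical format.

To adapt the discretization too, we may put an index cut for each mode at the front of the list. It counts the active indices of that mode.

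If $t'<t$, then $t'\subseteq t$ or $t'\cap t=\varnothing$. Hence $S_{[t']}$ multiplies $x^{[t]}$ from the left or from the right. If $t$ is an index cut, the multiplication is from the right, so zero rows stay zero. This proves (2.1).

**HSS matrices.** Let $\mathcal I=\{1,\dots,n\}^2$ and fix a cluster tree. Each cluster $c$ other than the root has complement $\bar c$ and gives two rank cuts, $x(c,\bar c)$ and $x(\bar c,c)^{\mathsf T}$. The HSS rank is the largest of these ranks. List smaller clusters first.

By symmetry, it suffices to check (2.1) for the block $x(c,\bar c)$ and an earlier cut with cluster $a$. If $a\subseteq c$, a row cut of $a$ multiplies this block from the left, and a column cut does not touch it. If $a\cap c=\varnothing$, a row cut does not touch it, and a column cut multiplies it from the right.

**Size.** Fix exponents $1\le p_t\le p$ and set

$$|x|=\sum_{t=1}^m\operatorname{rk}_t(x)^{p_t}.$$

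For a nonzero tensor train with mode sizes at most $n$ and $p_t=2$, the number of stored entries lies between $|x|$ and $3n|x|$.

### 2.2 Operator equation and error estimator

In a tensor format, consider

$$Au=f,\qquad\|I-A\|_{\mathcal H\to\mathcal H}\le\rho,\qquad0<\rho<1.\tag{2.2}$$

Every bounded, coercive, self-adjoint operator satisfies this after scaling. We assume that $f$ is finitely supported and that $A$ preserves finite support. The estimator $\eta(v)=\|f-Av\|$ satisfies

$$(1-\rho)\|u-v\|\le\eta(v)\le2\|u-v\|.\tag{2.3}$$

Refinement is the Richardson step $v\mapsto v+f-Av$. It multiplies the residual by $I-A$ and thus reduces $\eta$ by the factor $\rho$.

### 2.3 Coarsening

Let $F\in\mathcal H$ be finitely supported, and fix any format.

**Forward sweep.** Put $z_0=F$ and treat $t=1,\dots,m$ in order. At a rank cut, let $s_{t,1}\ge s_{t,2}\ge\cdots$ be the singular values of $z_{t-1}^{[t]}$, with left singular vectors $a_{t,i}$. At an index cut, let $s_{t,i}$ be the row norms in decreasing order, with the corresponding coordinate vectors $a_{t,i}$. Extend the sequence by zeros.

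Choose a threshold $b_t\ge0$, let $N_t=\#\{i:s_{t,i}^2>b_t\}$, and set

$$\theta_{t,i}=\Big(1-\frac{b_t}{s_{t,i}^2}\Big)^{1/2},\qquad S_t=\sum_{i\le N_t}\theta_{t,i}\,a_{t,i}a_{t,i}^*,\qquad T_t=(S_t)_{[t]},\qquad z_t=T_tz_{t-1}.$$

Each $S_t$ is admissible, and each $T_t$ is a self-adjoint contraction.

**Adjoint sweep and score.** The output and its score are

$$w=T_1T_2\cdots T_m\,z_m,\qquad\Phi=\sum_{t=1}^m\Phi_t,\qquad\Phi_t=\sum_{i\ge1}\min\{s_{t,i}^2,b_t\}.\tag{2.4}$$

**Thresholds.** For prescribed ranks $R_t$, use

$$b_t=s_{t,R_t+1}^2.\tag{2.5}$$

For a common price $\beta>0$, use

$$b_t=\max_{i\ge1}\,\min\{s_{t,i}^2,\ \beta\,i^{\,p_t-1}\}.\tag{2.6}$$

**Cost.** As usual, we count an SVD as an exact operation of cubic cost. At a rank cut of a tensor format, write $S_t=Z_t\Theta_tZ_t^*$, where $Z_t$ has the columns $a_{t,i}$, $i\le N_t$, and $\Theta_t=\operatorname{diag}(\theta_{t,i})$. These bases are nested, so $z_m$ is a tree network with the bases $Z_t$. The adjoint sweep treats parents before children, and $T_t$ simply inserts $\Theta_t$ on the edge $t$ of this network. At an index cut it scales the rows of one leaf.

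For tensor trains, the method is therefore the TT-SVD with one change. If $U\Sigma V^*$ is the truncated SVD at step $k$, then

$$\text{the $k$-th core is }U\Theta_k,\qquad\text{the next remainder is }\Theta_k\Sigma V^*.$$

Suppose $F$ is given with ranks at most $q$ and mode sizes at most $n$. Visit the cuts depth first and move the orthogonality centre along the edges by QR factorizations. Each edge is crossed a bounded number of times. The work is $O(dnq^3)$ for tensor trains and $O(dnq^2+dq^4)$ for binary trees, plus one sort per index cut.

In the Tucker format, a sum of $N$ elementary tensors keeps this form during both sweeps. The Gram matrices of the matricizations follow from pairwise inner products, so the work is polynomial in $d$, $n$ and $N$.

**Algorithm 1** (adaptive low-rank solver). The parameters are $0<\mu<1$ and $0<\lambda\le(1-\rho)\mu/16$. Start with $u_0=0$ and write $\eta_\ell=\eta(u_\ell)$. For $\ell=0,1,\dots$, as long as $\eta_\ell>0$:

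1. Starting from $F=u_\ell$, apply Richardson steps until $\eta(F)\le\lambda\eta_\ell$.
2. Put $\tau=\mu\eta_\ell/4$ and $B=1$.
3. Coarsen $F$ by rule (2.6) with $\beta=\tau^2/B$.
4. If $\Phi\le\tau^2$, accept $u_{\ell+1}=w$. Otherwise double $B$ and return to step 3.

## 3 Optimality theorems

The first two theorems hold in every format and for every finitely supported $F$.

**Theorem 3.1 (Prescribed ranks).** *Let $0\le r_t\le R_t$ be integers. Coarsening with rule (2.5) returns $w$ with $\operatorname{rk}_t(w)\le R_t$ for all $t$, and*

$$\boxed{\ \|F-w\|^2\le\Big(\max_t\frac{R_t+1}{R_t+1-r_t}\Big)\inf\big\{\|F-v\|^2:\operatorname{rk}_t(v)\le r_t\text{ for all }t\big\}.\ }$$

Rule (2.5) does not use the $r_t$, so one output satisfies all these inequalities at once. With a common price, the method also finds the distribution of the ranks.

**Theorem 3.2 (Common price).** *Coarsening with rule (2.6) returns $w$ such that*

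$$\max\big\{\|F-w\|^2,\ \beta|w|\big\}\le\Phi\le2\|F-v\|^2+2^p\beta|v|\qquad\text{for all }v\in\mathcal H.$$

**Theorem 3.3 (Instance optimality).** *Under the assumptions of Section 2.2, each phase of Algorithm 1 ends after finitely many steps with $\eta_{\ell+1}\le\mu\eta_\ell$. Every iterate satisfies*

$$\boxed{\ \|u-u_\ell\|\le\frac{16}{1-\rho}\ \inf_{2^{p+2}|v|\le|u_\ell|}\|u-v\|.\ }$$

*A phase uses at most $K=\lceil\log\lambda/\log\rho\rceil$ Richardson steps and $p+3+\log_2|F|$ coarsenings. If $\operatorname{rk}_t(v-Av)\le\kappa\operatorname{rk}_t(v)$ for all $t$ and $v$, with some $\kappa\ge1$, then*

$$|F|\le(2K\kappa^K)^p\,\big(|u_\ell|+|f|\big).$$

No constant depends on $d$ or on the tree, except through $\rho$ and $\kappa$. For example, let $I-A$ be a sum of products of two banded matrices acting on the modes $j$ and $j+1$, with one term for each $j$ and norms summing to at most $\rho$. In the tensor train format, $\kappa$ then depends only on the bandwidth.

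### 3.1 Overview of the proof

The score is the energy that the forward sweep removes from $F$. We compare it with the energy that the same linear sweep removes from $F-v$, where $v$ is a competitor.

By (2.1), the competitor still has rank at most $\operatorname{rk}_t(v)$ when the sweep reaches cut $t$. It can therefore account for at most $\operatorname{rk}_t(v)$ of the terms in $\Phi_t$. The other terms are removed from $F-v$, and these losses telescope to at most $\|F-v\|^2$, however many cuts there are.

Small energy loss does not by itself make $z_m$ close to $F$, because the $T_t$ do not commute. The adjoint sweep repairs this. The step from Theorem 3.2 to Theorem 3.3 follows the argument outlined in [FGN26].

### 3.2 The energy estimate

**Lemma 3.4.** *For every choice of thresholds $b_t\ge0$, the quantities in (2.4) satisfy:*

1. *$\operatorname{rk}_t(w)\le N_t$ for all $t$;*
2. *$\|F-w\|^2\le\Phi$;*
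3. *$\Phi\le\|F-v\|^2+\sum_tb_t\operatorname{rk}_t(v)$ for all $v\in\mathcal H$ with $|v|<\infty$.*

*Proof.* **Ranks.** Every $y$ satisfies $\operatorname{rk}_t(T_ty)\le N_t$. In the formula for $w$, the operators applied after $T_t$ are $T_{t-1},\dots,T_1$. By (2.1), they do not increase $\operatorname{rk}_t$.

**Error.** Put $D_t=(I-S_t^2)^{1/2}$. This operator is admissible at $t$, and

$$\|y\|^2-\|T_ty\|^2=\|D_ty^{[t]}\|^2\qquad(y\in\mathcal H).\tag{3.1}$$

It multiplies $a_{t,i}$ by $\sqrt{b_t}/s_{t,i}$ for $i\le N_t$ and is the identity on the orthogonal complement of these vectors. The singular values, or row norms, of $D_tz_{t-1}^{[t]}$ are therefore

$$\min\{s_{t,i},\sqrt{b_t}\},\qquad i=1,2,\dots,\tag{3.2}$$

in decreasing order. Taking $y=z_{t-1}$ in (3.1) gives $\|z_{t-1}\|^2-\|z_t\|^2=\Phi_t$.

With the contraction $T=T_m\cdots T_1$, we obtain $\Phi=\|F\|^2-\|TF\|^2$ and $w=T^*TF$. The operator $E=I-T^*T$ satisfies $0\le E\le I$, hence $E^2\le E$. Thus

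$$\|F-w\|^2=\langle E^2F,F\rangle\le\langle EF,F\rangle=\Phi.$$

**Comparison.** Put $v_0=v$, $v_t=T_tv_{t-1}$ and $e_t=z_t-v_t$, so that $e_t=T_te_{t-1}$. Let $r=\operatorname{rk}_t(v)$. By (2.1), $\operatorname{rk}_t(v_{t-1})\le r$. Hence $D_tv_{t-1}^{[t]}$ has rank at most $r$ at a rank cut, and at most $r$ nonzero rows at an index cut.

Apply the Eckart–Young theorem in the first case, and discard those rows in the second. With (3.1) and (3.2), this gives

$$\|e_{t-1}\|^2-\|e_t\|^2=\big\|D_tz_{t-1}^{[t]}-D_tv_{t-1}^{[t]}\big\|^2\ge\sum_{i>r}\min\{s_{t,i}^2,b_t\}\ge\Phi_t-r\,b_t.$$

Sum over $t$. The left-hand sides add up to at most $\|e_0\|^2=\|F-v\|^2$. ∎

### 3.3 Proofs of the theorems

*Proof of Theorem 3.1.* Rule (2.5) gives $N_t\le R_t$ and $\Phi_t\ge(R_t+1)b_t$. Let $\gamma=\max_tr_t/(R_t+1)<1$. If $\operatorname{rk}_t(v)\le r_t$ for all $t$, then $b_t\operatorname{rk}_t(v)\le\gamma\Phi_t$. Lemma 3.4(3) yields $(1-\gamma)\Phi\le\|F-v\|^2$. Parts (1) and (2) of the lemma finish the proof. ∎

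*Proof of Theorem 3.2.* Suppose $N_t\ge1$. By (2.6),

$$\min\{s_{t,N_t}^2,\beta N_t^{p_t-1}\}\le b_t<s_{t,N_t}^2.$$

Hence $\beta N_t^{p_t-1}\le b_t$, and $\beta N_t^{p_t}\le N_tb_t\le\Phi_t$. The last bound is trivial for $N_t=0$. Summing and using Lemma 3.4(1) gives $\beta|w|\le\Phi$. The bound for $\|F-w\|^2$ is Lemma 3.4(2).

For the upper bound on $\Phi$, assume $|v|<\infty$. Let $r=\operatorname{rk}_t(v)$, and let $i$ attain the maximum in (2.6). Then $s_{t,i}^2\ge b_t$, so $\Phi_t\ge ib_t$. Also $b_t\le\beta i^{p_t-1}$. If $i\ge2r$, then $rb_t\le\Phi_t/2$. If $i<2r$, then $rb_t\le2^{p-1}\beta r^{p_t}$. Lemma 3.4(3) now gives

$$\Phi\le\|F-v\|^2+\tfrac12\Phi+2^{p-1}\beta|v|.\qquad∎$$

*Proof of Theorem 3.3.* Consider phase $\ell$, and assume inductively that $\eta_\ell\le\eta_0$. Step 1 ends after at most $K$ steps, and (2.3) gives

$$\|u-F\|\le\frac{\lambda\eta_\ell}{1-\rho}\le\frac\tau4.$$

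Call $v$ *good* if $\|u-v\|\le\tau/4$ and $|v|<\infty$. In particular, $F$ is good. A good $v$ is nonzero, since $\|u\|\ge\eta_0/2>\tau/4$, and hence $|v|\ge1$.

If $v$ is good and $B\ge2^{p+1}|v|$, then $\|F-v\|\le\tau/2$. Theorem 3.2 gives

$$\Phi\le\frac{\tau^2}2+2^p\frac{\tau^2}B|v|\le\tau^2.$$

So the phase terminates, and the accepted budget satisfies $B<2^{p+2}|v|$ for every good $v$. The choice $v=F$ bounds the number of coarsenings.

For the accepted $w=u_{\ell+1}$, Theorem 3.2 gives $|w|\le\Phi/\beta\le B$ and $\|F-w\|\le\tau$. Therefore

$$\eta_{\ell+1}\le\eta(F)+2\|F-w\|\le(\lambda+\mu/2)\eta_\ell\le\mu\eta_\ell.$$

Now let $2^{p+2}|v|\le|u_{\ell+1}|$. Then $2^{p+2}|v|\le B$, so $v$ is not good, and

$$\|u-v\|>\frac\tau4=\frac{\mu\eta_\ell}{16}\ge\frac{\eta_{\ell+1}}{16}\ge\frac{1-\rho}{16}\|u-u_{\ell+1}\|.$$

This proves instance optimality at level $\ell+1$. At level $0$ the only competitor is $v=0$.

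Finally, $\operatorname{rk}_t$ is subadditive. A Richardson step thus changes it from $r$ to at most $\kappa r+\operatorname{rk}_t(f)$. It follows that $\operatorname{rk}_t(F)\le\kappa^K\big(\operatorname{rk}_t(u_\ell)+K\operatorname{rk}_t(f)\big)$. Raise this to the power $p_t$ and sum over $t$. ∎

## 4 Sharpness

In this section all cuts are rank cuts. Write $\sigma_r(F)$ for the distance from $F$ to the tensors whose ranks are all at most $r$.

### 4.1 The classical truncation

A fixed increase of the rank does not rescue the TT-SVD. Let $d\ge4$ and $R\ge3$, and let $e_0,\dots,e_{R-1}$ be orthonormal. Let $g_k$ be the elementary tensor with $e_1$ in the modes $k$ and $k+1$ and $e_0$ elsewhere. Put

$$F=2e_0^{\otimes d}+2\sum_{i=1}^{R-1}e_i\otimes e_0^{\otimes(d-2)}\otimes e_i+\sum_{k=2}^{d-2}g_k.$$

Without the middle sum, the tensor train ranks are at most three. Hence $\sigma_3(F)^2\le4(R-1)$.

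Run the TT-SVD at rank $R$. Nothing is removed at the first cut. At cut $k\in\{2,\dots,d-2\}$, once $g_2,\dots,g_{k-1}$ have been removed, the matricization has $R+1$ mutually orthogonal nonzero rows. One of them comes from $g_k$ and has norm one, and the others have norm at least two. So $g_k$ is removed too, and the total squared error is $d-3$.

For $R=5$, Theorem 3.1 bounds the squared error of our method by $32$, for every $d$.

### 4.2 Lower bounds for all algorithms

Here algorithms are deterministic, run in polynomial time in the bit model, and have rational input and output. In the Tucker format, $F$ is given by its list of nonzero entries. The output consists of bases of subspaces $U_1,\dots,U_d$, and the error is the distance from $F$ to $U_1\otimes\dots\otimes U_d$. The method of Section 2.3 applies to such inputs, with $U_j=\operatorname{ran}S_j$.

**Theorem 4.1.** *Assume $\mathrm P\ne\mathrm{NP}$, and let $\varepsilon>0$.*

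1. *There is no constant $C$ for which an algorithm, given a tensor train $F$ and a number $r$, always returns a tensor train of rank at most $r$ with squared error at most $C\sigma_r(F)^2$.*
2. *For fixed $r\ge3$, no algorithm always returns Tucker subspaces of dimension at most $r$ with squared error at most $(r-1-\varepsilon)\sigma_r(F)^2$.*
3. *Assume also the Unique Games Conjecture. For fixed $2\le r\le R$, no algorithm always returns Tucker subspaces of dimension at most $R$ with squared error at most $\big(\frac R{R+1-r}-\varepsilon\big)\sigma_r(F)^2$.*

Let $G$ be a $q$-uniform hypergraph with vertex set $V$, $n=\#V$, and edges $E_1,\dots,E_M$, where $M\ge1$. Let $\operatorname{vc}(G)$ be the least size of a vertex set that meets every edge. We use two published results.

- **[DGKR05]** For $q\ge3$ and $\varepsilon>0$, it is NP-hard to approximate $\operatorname{vc}(G)$ within the factor $q-1-\varepsilon$.
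- **[BK10]** Assume the Unique Games Conjecture, and let $q\ge2$ and $\delta>0$. It is NP-hard to distinguish the following two cases. In the first, there are disjoint sets $V_1,\dots,V_q\subseteq V$, each of size at least $(1-\delta)n/q$, such that every edge has at most one vertex in each. In the second, $\operatorname{vc}(G)\ge(1-\delta)n$.

*Proof of parts 2 and 3.* Add a symbol $*$ to $V$. Give each edge $E_k$ a mode with orthonormal basis $\{e_c:c\in E_k\cup\{*\}\}$. For $x\in V\cup\{*\}$, put $c_k(x)=x$ if $x\in E_k$, and $c_k(x)=*$ otherwise. Add $\lceil\log_2(n+1)\rceil$ modes of dimension two, and choose distinct basis tensors $h_x$ in their product. Define

$$F=\sum_{x\in V\cup\{*\}}\alpha_x\,e_{c_1(x)}\otimes\dots\otimes e_{c_M(x)}\otimes h_x,\qquad\alpha_*=n,\qquad\alpha_x=1\quad(x\in V).$$

We claim that all subspaces of dimension at most $q$ give squared error at least $\operatorname{vc}(G)$. Enlarging them, we may assume that they have dimension $q$ in the edge modes and are the whole space in the binary modes. Let $P_k$ be the orthogonal projector in the $k$-th edge mode, and put $\pi_k(c)=1-\|P_ke_c\|^2$. This mode has dimension $q+1$, so $\pi_k$ is a probability vector. Since the $h_x$ are orthonormal, the squared error equals

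$$\sum_x\alpha_x^2\Big(1-\prod_{k=1}^M\big(1-\pi_k(c_k(x))\big)\Big).\tag{4.1}$$

Draw $\xi_k$ from $\pi_k$, independently for each $k$. Then (4.1) is the expectation of $\sum\alpha_x^2$, summed over those $x$ with $c_k(x)=\xi_k$ for some $k$. If some $\xi_k$ equals $*$, this sum is at least $n^2\ge\operatorname{vc}(G)$. Otherwise the $\xi_k$ form a vertex cover. The claim follows.

Conversely, let $r\ge2$, and let $W\subseteq V$ have at most $r-1$ vertices in each edge. Keeping the terms with $x\in W\cup\{*\}$ gives a tensor with Tucker ranks at most $r$. Hence

$$\sigma_r(F)^2\le n-\#W.\tag{4.2}$$

For part 2, take $q=r$, and let $W$ be the complement of a minimum vertex cover. Then $\sigma_r(F)^2=\operatorname{vc}(G)$. The squared error of given subspaces can be computed in polynomial time from the nonzero entries of $F$. An algorithm as in part 2 would thus contradict [DGKR05].

For part 3, take $q=R$. In the first case of [BK10], the choice $W=V_1\cup\dots\cup V_{r-1}$ in (4.2) gives

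$$\sigma_r(F)^2\le\Big(\frac{R+1-r}R+\delta\Big)n.$$

In the second case, every output has squared error at least $(1-\delta)n$. For small $\delta$, an algorithm as in part 3 would distinguish the two cases. ∎

*Proof of part 1.* Let $q\ge3$, $D=(nM)^2$ and $r=(q-1)D+n$. Give the edge $E_k$ the two modes $2k-1$ and $2k$, each with orthonormal basis $\{e_{x,i}:x\in V,\ 1\le i\le D\}$. A last mode has the basis $\{e_x:x\in V\}$. Define

$$\psi_{k,x}=\begin{cases}D^{-1/2}\sum_ie_{x,i}\otimes e_{x,i},&x\in E_k,\\ e_{x,1}\otimes e_{x,1},&x\notin E_k,\end{cases}\qquad F=\sum_{x\in V}\psi_{1,x}\otimes\dots\otimes\psi_{M,x}\otimes e_x.$$

This is a rational tensor train of polynomial size. Deleting the terms of a vertex cover leaves ranks at most $r$, so $\sigma_r(F)^2\le\operatorname{vc}(G)$.

Let $w$ have ranks at most $r$, and let $P_j$ be the orthogonal projector onto the column space of its matricization $\{1,\dots,j\}$. These spaces are nested, that is, $P_j=P_j(P_{j-1}\otimes I)$. Put $y_{0,x}=1$ and $y_{k,x}=P_{2k}(\psi_{1,x}\otimes\dots\otimes\psi_{k,x})$. Then

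$$\|F-w\|^2\ge\sum_x\big(1-\|y_{M,x}\|^2\big),\qquad y_{k,x}=P_{2k}(P_{2k-1}\otimes I)(y_{k-1,x}\otimes\psi_{k,x}).$$

In particular, $\|y_{k,x}\|\le\|y_{k-1,x}\|$. For $x\in E_k$, write $y_{k-1,x}=\|y_{k-1,x}\|\,\hat y_x$ with a unit vector $\hat y_x$, and put

$$\pi_k(x)=1-\frac1D\sum_{i=1}^D\|P_{2k-1}(\hat y_x\otimes e_{x,i})\|^2\in[0,1].$$

The recursion gives $\|y_{k,x}\|^2\le(1-\pi_k(x))\|y_{k-1,x}\|^2$, and hence

$$\|F-w\|^2\ge\sum_x\Big(1-\prod_{k:\,x\in E_k}(1-\pi_k(x))\Big).\tag{4.3}$$

The $qD$ vectors $\hat y_x\otimes e_{x,i}$ with $x\in E_k$ are orthonormal, and $P_{2k-1}$ has rank at most $r$. Therefore $\sum_{x\in E_k}\pi_k(x)\ge q-r/D=1-n/D$.

We can thus let the edges choose independently, so that $E_k$ picks its vertex $x$ with probability at most $\pi_k(x)$ and picks nothing with probability $n/D$. By (4.3), the expected number of distinct vertices picked is at most $\|F-w\|^2$. The expected number of edges that pick nothing is $Mn/D\le1/2$. Adding one vertex for each such edge produces a vertex cover, so

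$$\|F-w\|^2\ge\operatorname{vc}(G)-\tfrac12\ge\tfrac12\operatorname{vc}(G).$$

The error of a rational tensor train is computable in polynomial time. An algorithm with constant $C$ would therefore approximate $\operatorname{vc}(G)$ within the factor $2C$ for every fixed $q$. For $q>2C+2$ this contradicts [DGKR05]. ∎

For the Tucker format, Theorems 3.1 and 4.1 determine the best constant, under the stated complexity assumptions, up to replacing $R+1$ by $R$ in the numerator. For tensor trains, they show that a universal constant is attainable at doubled rank and, unless $\mathrm P=\mathrm{NP}$, not at equal rank. We have not determined how fast the best equal-rank constant for tensor trains grows with $r$.
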